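\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),font=\normalfont,leftmargin=2.2em}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\IC}{\mathrm{IC}}\newcommand{\IH}{\mathit{IH}}
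\newcommand{\GL}{\mathrm{GL}}\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\rB}{\mathrm{B}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\im}{im}

\begin{document}

\title[Harmonic maps to buildings and $P=W$]{Harmonic maps to Euclidean buildings and the $P=W$ conjecture in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety and $G$ a connected complex reductive group. We prove that the non-abelian Hodge correspondence identifies the perverse filtration of the Hitchin map with the weight filtration of the $G$-character variety of $X$, on the intersection cohomology of every irreducible component. For curves this contains the $PI=WI$ conjecture and gives a new proof of the $P=W$ theorem. The proof is local on the Hitchin base. It starts from the unicity of the spectral data of harmonic maps to buildings, which we use to put Betti mixed Hodge structures on the cohomology of the Hitchin fibers.
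\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Equivariant harmonic maps attach holomorphic data to representations of the fundamental group of an algebraic variety. With complex coefficients the target is a symmetric space and one obtains a Higgs bundle. This gives a homeomorphism between the character variety and the Dolbeault moduli space \cite{Hit87,Cor88,Sim92,Sim94}. With non-archimedean coefficients the target is a Euclidean building \cite{GS92}, and what remains of the Higgs field is its spectrum, a multivalued $1$-form. Deng and Mese \cite[Theorem C]{DM24} showed that, over a local field, this form depends only on the representation.

Katzarkov, Noll, Pandit and Simpson \cite{KNPS15} proposed that the non-archimedean theory describes the archimedean one at infinity, and that this should explain the $P=W$ conjecture of de Cataldo, Hausel and Migliorini \cite{dCHM12}. The proofs of that conjecture in \cite{MS24,HMMS22,MSY25} take another route. They rely on tautological generators of the cohomology ring, which are special to curves. In this paper we deduce $P=W$ from the unicity of spectral data. The argument uses no generators, and it applies to every smooth projective variety and every connected reductive group.

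\subsection{Main results}
Let $X$ be a smooth complex projective variety and $G$ a connected complex reductive group. We identify the reduced moduli spaces $M_\rB(X,G)$ and $M_\Dol(X,G)$ by Simpson's homeomorphism. Irreducible components and their normalizations are topological notions. Hence the normalization $Y$ of an irreducible component is one topological space with two structures of normal algebraic variety, $Y_\rB$ and $Y_\Dol$.

The first structure gives the weight filtration $W$ on the rational intersection cohomology $\IH^*(Y)$, which is also that of the component itself. The second gives the proper Hitchin map $h$ from $Y_\Dol$ to an affine space. We shall see that $\dim Y=2k$, where $k=\dim h(Y)$. The perverse filtration is
\[
P_i\IH^j(Y):=\im\Big(H^j\big({}^p\tau_{\le i+k}Rh_*\IC_Y\big)\to \IH^j(Y)\Big).
\]

\begin{thmx}\label{main:PW}
For every $X$, $G$ and $Y$ as above, and all $i,j$,
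\[
P_i\IH^j(Y_\Dol)=W_{2i}\IH^j(Y_\rB)=W_{2i+1}\IH^j(Y_\rB).
\]
\end{thmx}

When $X$ is a curve, $G=\mathrm{PGL}_n$ and $Y$ is a component of degree prime to $n$, Theorem~\ref{main:PW} is equivalent to the original conjecture for $\GL_n$. That case was proved in \cite{dCHM12} for $n=2$ and in \cite{MS24,HMMS22,MSY25} for all $n$. The formulation in intersection cohomology, known as $PI=WI$, was proposed by de Cataldo and Maulik \cite{dCM20}. Felisetti and Mauri \cite{FM22} proved it for the $\GL_n$ and $\mathrm{SL}_n$ character varieties of curves that admit symplectic resolutions. General reductive groups over curves are the subject of a recent preprint of Su \cite{Su26}. For $\dim X\ge 2$, the earlier results we know concern abelian varieties \cite{BKU23} and varieties with nilpotent fundamental group \cite{BFG26}.

\begin{corx}\label{main:cor}
In the situation of Theorem~\ref{main:PW}, the following hold.
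\begin{enumerate}
\item The perverse filtration depends on $X$ only through the group $\pi_1(X)$.
\item (Curious hard Lefschetz.) There is a class $\omega\in H^2(Y_\rB,\bQ)$ of type $(2,2)$ such that
\[
\omega^l:\Gr^W_{2k-2l}\IH^j(Y_\rB)\longrightarrow \Gr^W_{2k+2l}\IH^{j+2l}(Y_\rB)
\]
is an isomorphism for all $j$ and all $l\ge0$.
\item If $Y$ is a rational homology manifold, then $P_i\cup P_{i'}\subset P_{i+i'}$.
\end{enumerate}
\end{corx}

Assertion (ii) involves only the character variety, so it is a restriction on fundamental groups of projective manifolds.

The identity $P=W$ also holds on each Hitchin fiber, however singular. The cohomology of a fiber is a stalk of $Rh_*\IC_Y$, and so has a perverse filtration.

\begin{thmx}\label{main:local}
Let $F$ be a connected component of a fiber of $h$. Then $H^*(F,\IC_Y)$ carries a mixed Hodge structure such that
\begin{enumerate}
\item the restriction $\IH^*(Y_\rB)\to H^*(F,\IC_Y)$ is a morphism of mixed Hodge structures, and so is the cup product if $Y$ is a rational homology manifold;
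\item $P_i=W_{2i}=W_{2i+1}$ on $H^*(F,\IC_Y)$.
\end{enumerate}
\end{thmx}

This is not the mixed Hodge structure of the projective variety $F$. For a smooth fiber, $H^1(F)$ receives weight two.

We outline the proof. In \S\ref{sec:unicity} we extend the unicity theorem of \cite{DM24}, on a compact curve, to arbitrary non-archimedean fields. It follows that the rescaled Hitchin map is asymptotically a continuous function of the logarithmic sizes of regular functions on $Y_\rB$. In \S\ref{sec:MHS} we deduce that preimages of open sets of the Hitchin base are interleaved with tubes in an algebraic degeneration of $Y_\rB$. Their cohomology therefore has weights, and these come from an endomorphism of the complex $Rh_*\IC_Y$. By the decomposition theorem it then suffices to compute weights at a general point of each support. This is done in \S\S\ref{sec:support}--\ref{sec:proof}.

Several ingredients have precedents. The relation between the Hitchin map and valuations goes back to \cite{DDW00} in rank two. In higher rank, limits of harmonic bundles as maps to buildings are studied in \cite{KNPS15,Moc16,SS25}, following \cite{Par12}. Mauri, Mazzon and Stevenson \cite{MMS22} showed, under a technical hypothesis, that the geometric conjecture of \cite{KNPS15} implies $P=W$ in top weight. That conjecture was recently proved in rank two by Huang and Su \cite{HS26}; we do not use it. Proposition~\ref{prop:free} is a version of Ng\^o's support theorem \cite{Ngo10}; see \cite{Sch23} for Lagrangian fibrations with smooth total space. We prove it with Hamiltonian torus actions near singular fibers, an idea from the theory of integrable systems \cite{Zun96}.

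\subsection{Notation and Convention}
\begin{enumerate}[label=(\alph*)]
\item Cohomology has rational coefficients unless stated otherwise. MHS means mixed Hodge structure.
\item The complex $\IC=\IC_Y$ is normalized to be $\bQ$, in degree $0$, on the smooth locus. It is a topological invariant \cite{GM83}. If $d=\dim Y$, then $\cD$ denotes the dualizing complex of $Y$ twisted by $(-d)[-2d]$. The intersection pairing is a map $\IC\otimes\IC\to\cD$.
\item The \emph{weight operator} of a MHS $H$ is the automorphism of $H_\bC$ which is $2^{p+q}$ on the piece $I^{p,q}$ of Deligne's bigrading. It is functorial in $H$.
\item A class \emph{of type $(p,p)$} is one that defines a morphism of MHS from $\bQ(-p)$.
\item Limits of sequences are taken along a fixed non-principal ultrafilter.
\end{enumerate}

\section{Technical preliminary}\label{sec:prelim}

\subsection{Higgs bundles on a curve}\label{subsec:curve}
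Let $C$ be a smooth projective curve of genus at least two, and let $M$ be the space $M_\rB(C,\GL_n)=M_\Dol(C,\GL_n)$. A point of $M$ is a semisimple flat bundle with monodromy $\varrho$. A harmonic metric decomposes its connection as $\nabla+\theta+\theta^\dagger$, with $\nabla$ unitary. Put
\[
\bA:=\bigoplus_{a=1}^nH^0(C,K_C^a),\qquad h:=(\tr\theta^a)_a:M\to\bA .
\]
The group $\bC^*$ scales $\theta$ and acts on $\bA$ with weights $1,\dots,n$. We write $|\phi|:=\max_a\|\phi_a\|^{1/a}$ for $\phi\in\bA$. We use the following facts.

\begin{enumerate}[label=(M\arabic*),leftmargin=3em]
\item The map $h$ is projective and $\bC^*$-equivariant for the Dolbeault structure, and $\sup_C|\theta|\le c\,(1+|h|)$ for a constant $c$ \cite{Sim92,Sim94}, \cite[\S2]{Moc16}.
\item The ranks and multiplicities of the simple summands define a finite stratification of $M$, smooth and algebraic for both structures. Each stratum is an \'etale quotient of an open subset of a product of moduli spaces of stable Higgs bundles. Its $L^2$-metric is hyperk\"ahler, with $I$ the Dolbeault and $J$ the Betti complex structure. The $I$-holomorphic symplectic form $\sigma$ has weight one under $\bC^*$, and a positive multiple of $\|\theta\|^2_{L^2}$ is a K\"ahler potential for $J$ \cite{Hit87}.
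\item The nilpotent cone $h^{-1}(0)$ meets each stratum in a $\sigma$-isotropic subvariety \cite{Lau88}.
\end{enumerate}

Let $R$ be the countable $\bQ$-algebra generated by the functions $\tr\varrho(\gamma)$, $\gamma\in\pi_1(C)$. Fix finitely many traces $x_1,\dots,x_r$ generating the coordinate ring of $M_\rB(C,\GL_n)$.

\begin{lem}\label{lem:growth}
The ratio of $1+|h|$ and $1+\max_i\log^+|x_i|$ is bounded above and below on $M$ by positive constants.
\end{lem}

\begin{proof}
Parallel transport along a path of length $l$ has norm at most $\exp(c\,l\sup|\theta|)$. With (M1), this bounds the traces in terms of $|h|$.

Conversely, the map $(x_i)$ is proper and semialgebraic on the Kempf--Ness set of representations of minimal norm in their conjugacy class. So $\varrho$ is conjugate to a representation in which the generators and their inverses are bounded by a fixed polynomial in $\max|x_i|$. Send the vertices of a fixed invariant triangulation of the universal cover of $C$ to an orbit in $\GL_n(\bC)/U(n)$, and extend by geodesic coning. This gives an equivariant map with Lipschitz constant $O(1+\max\log^+|x_i|)$. The harmonic map minimizes energy, so $\|\theta\|_{L^2}$ obeys the same bound. Finally $|\tr\theta^a|^{2/a}\le c|\theta|^2$ pointwise and $\bA$ is finite dimensional, so $|h|\le c\|\theta\|_{L^2}$.
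\end{proof}

\begin{lem}\label{lem:omega}
There is a class $\omega\in H^2(M,\bZ)$ which is $h$-ample for the Dolbeault structure and of type $(2,2)$ for the Betti structure.
\end{lem}

\begin{proof}
A power of the line bundle $\det R\Gamma(C,E\otimes K_C^{1/2})^{-1}$ descends to an $h$-ample line bundle on the moduli space of Higgs bundles $(E,\theta)$ \cite{Fal93,Sim94}. Let $\omega$ be its class. By Grothendieck--Riemann--Roch, the pullback of $\omega$ to the moduli stack of stable objects is a multiple of $\int_C\mathrm{ch}_2$ of the universal bundle. On the Betti stack this class has type $(2,2)$ \cite{She17}. That stack is a $\bC^*$-gerbe over the stable locus $M^s$, so pullback from $M^s$ is injective in rational cohomology.

It remains to see that $H^2(M)\to H^2(M^s)$ is injective. The character variety has rational singularities, and $M\setminus M^s$ has codimension at least two \cite{BS23}. Let $\mu:\widetilde M\to M$ be a resolution which is an isomorphism over $M^s$. Then $R^1\mu_*\bQ=0$, so $\mu^*$ is injective on $H^2$. If a class vanishes on $M^s$, its pullback is the class of an exceptional $\bQ$-divisor which is numerically trivial over $M$. It is zero by the negativity lemma.
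\end{proof}

\subsection{Restriction to a curve}\label{subsec:reduction}
Let $X$, $G$ and $Y$ be as in the introduction. Choose an embedding $G\subset\GL_n$ and a morphism $C\to X$, surjective on fundamental groups, from a curve of genus at least two. We obtain a $\bC^*$-equivariant map
\[
\nu:Y\to M
\]
which is a morphism for both structures. It is finite on the Betti side \cite[\S9]{Sim94}. It is therefore proper with finite fibers, hence finite on the Dolbeault side too.

The Hitchin map of $(X,G)$ and the map $h\circ\nu$ are both proper maps from $Y_\Dol$ to affine varieties. So both are obtained from the affinization
\[
g:Y_\Dol\to B:=\operatorname{Spec}H^0(Y_\Dol,\mathcal O)
\]
by composing with a finite map. Finite direct images are exact for the perverse $t$-structure. Hence the two maps define the same perverse filtrations, and their fibers have the same connected components.

From now on $h:Y\to\bA$ denotes $h\circ\nu$, and we pull back $R$ and $\omega$ to $Y$. We let $\bS:=\bA\cup\{\infty\}$ be the one-point compactification, with a round metric.

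\section{Unicity of spectral data}\label{sec:unicity}

\subsection{Harmonic norms}
Let $L$ be a field with a non-archimedean absolute value, not necessarily discrete. The building of $\GL_n(L)$ is the space of diagonalizable norms on $L^n$. We need only the following kind of equivariant harmonic map into it.

\begin{dfn}\label{def:norm}
Let $V$ be an $L$-local system on $C$. A \emph{harmonic norm} on $V$ is a family of norms on the fibers over the complement $C^\circ$ of a finite set, with the following property. Near each point of $C^\circ$ there are a flat basis $(e_i)$ and harmonic functions $u_i$ such that
\[
\Big\|\sum a_ie_i\Big\|=\max_i|a_i|e^{u_i},
\]
and the $|du_i|$ are bounded uniformly on $C^\circ$. Such a basis is \emph{adapted}. The multivalued holomorphic $1$-form $\{\partial u_1,\dots,\partial u_n\}$ is the \emph{spectral datum} of the norm.
\end{dfn}

Harmonic norms induce harmonic norms on exterior powers, on local systems of homomorphisms, and on extensions of scalars to valued fields. Step 2 below shows in particular that the spectral datum does not depend on the adapted bases.

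\begin{prop}\label{prop:unicity}
The spectral datum of a harmonic norm on $V$ depends only on the semisimplification of $V$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $s$ be a local flat generator of a rank one local subsystem of a local system with a harmonic norm. On $C^\circ$ the function $\log\|s\|$ is locally a maximum of harmonic functions. It is Lipschitz near $C\setminus C^\circ$, so it extends as a subharmonic function. Its differential does not depend on $s$. Hence $dd^c\log\|s\|$ is an exact positive measure on $C$, and so it vanishes. Thus $\log\|s\|$ is harmonic. In particular a global flat section has constant norm.

\textbf{Step 2.} Consider two harmonic norms on the same $V$, with adapted bases $(e_i,u_i)$ and $(e'_i,u'_i)$ near a point $x$. By Step 1, the norm of $\wedge^m\mathrm{id}$, computed from one harmonic norm to the other, is constant for each $m$. Perform Gaussian elimination on the change of basis matrix, always choosing a pivot of maximal norm at $x$. This orders the two bases so that, for every $m$, the leading $m\times m$ minor realizes $\|\wedge^m\mathrm{id}\|$ at $x$. Then the harmonic function $\sum_{i\le m}(u_i-u'_i)$ has a local maximum at $x$, so it is constant. Hence $du_i=du'_i$ for all $i$.

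\textbf{Step 3.} Let $V'\subset V$ be a local subsystem of rank $m$. Near $x\in C^\circ$ write a flat generator of $\wedge^mV'$ as $s=\sum a_Ie_I$, and choose $I$ with $\|s\|_x=\|a_Ie_I\|_x$. By Step 1, $\log\|s\|-\log\|a_Ie_I\|$ is harmonic. It is non-negative and vanishes at $x$, so it vanishes near $x$. Therefore $V'$ is the graph of a map $\bigoplus_{i\in I}Le_i\to\bigoplus_{i\notin I}Le_i$ of norm at most one near $x$. Replacing the $e_i$, $i\in I$, by their lifts to $V'$ gives another adapted basis with the same $u_i$.

So the induced norms on $V'$ and $V/V'$ are harmonic, and the union of their spectral data is that of $V$. We conclude by applying Step 2 to the Jordan--H\"older factors.
\end{proof}

\subsection{Limits of harmonic bundles}
We use the following estimate of Mochizuki.

\begin{thm}[{\cite[\S2]{Moc16}}]\label{thm:Moc}
Consider a harmonic bundle $E$ of rank $n$ on the unit disk, with $\theta=f\,dz$. Let $\Sigma\subset\bC$ be a finite set whose minimal distance is $d\ge1$ and whose points have modulus at most $c_0d$. Suppose that $E=\bigoplus_{\alpha\in\Sigma}E_\alpha$ is an $f$-stable holomorphic decomposition, and that the eigenvalues of $f|_{E_\alpha}$ lie within $d/100$ of $\alpha$. Then the projections $\pi_\alpha$ satisfy
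\[
|\pi_\alpha-\pi_\alpha^\dagger|+|\nabla\pi_\alpha|\le c\,e^{-\varepsilon d}
\]
on the disk of radius $1/2$, where $c,\varepsilon>0$ depend only on $n$ and $c_0$.
\end{thm}

Given positive numbers $\ell_j\to\infty$, consider the ring of complex sequences $(z_j)$ with $\log^+|z_j|=O(\ell_j)$, and put $|(z_j)|:=\lim|z_j|^{1/\ell_j}$. Its quotient by the sequences of absolute value zero is a non-archimedean field $L$. Sharper forms of the estimates in the next proof can be found in \cite{SS25}.

\begin{lem}\label{lem:limit}
Let $y_j=[\varrho_j]\in M$, and suppose that the sequence $\ell_j^{-1}\cdot h(y_j)$ is bounded, with limit $\phi\in\bA$. Then there is an $L$-local system on $C$ with traces $(\tr\varrho_j(\gamma))_j$. It has a harmonic norm whose spectral datum $\{-\eta_1,\dots,-\eta_n\}$ satisfies $\sum_i\eta_i^a=\phi_a$ for $a=1,\dots,n$.
\end{lem}

\begin{proof}
Let $V_j$ be the harmonic bundle of $y_j$. Let $V_x$ be the space of sequences $v_j\in V_{j,x}$ with $\log^+|v_j|=O(\ell_j)$, modulo the kernel of $\|(v_j)\|_x:=\lim|v_j|^{1/\ell_j}$. By (M1) we have $\sup|\theta_j|=O(\ell_j)$. So parallel transport makes the $V_x$ into an $L$-local system of rank $n$ with the stated traces.

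We first show that
\begin{equation}\label{eq:normal}
\sup_C|[\theta_j,\theta_j^\dagger]|=o(\ell_j^2).
\end{equation}
If not, dilate a coordinate by $\ell_j$ around a point where the supremum is attained. The harmonic maps to $\GL_n(\bC)/U(n)$ then have bounded gradient. After composing with isometries, a subsequence converges smoothly to a harmonic map on $\bC$ whose Higgs field $f\,dz$ is bounded and has $[f,f^\dagger](0)\ne0$. The Bochner formula gives $\partial_z\partial_{\bar z}|f|^2\ge|[f,f^\dagger]|^2$. A bounded subharmonic function on $\bC$ is constant, so we have a contradiction.

Outside a finite set, the distinct branches $\eta_\alpha$ of the multivalued form defined by $\phi$ are locally holomorphic and pointwise distinct. Fix such a point $x$. On a small disk around $x$, let $\pi_\alpha$ be the spectral projection of $\theta_j$ for the eigenvalues near $\ell_j\eta_\alpha$. By \eqref{eq:normal},
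\begin{equation}\label{eq:theta}
\theta_j=\ell_j\sum_\alpha\eta_\alpha\pi_\alpha+o(\ell_j).
\end{equation}
The derivative of $\pi_\alpha$ for the flat connection is $\nabla\pi_\alpha+[\theta_j^\dagger,\pi_\alpha-\pi_\alpha^\dagger]$. It is $O(e^{-\varepsilon\ell_j})$ for some $\varepsilon>0$ by Theorem~\ref{thm:Moc}, or zero if there is only one branch.

Shrink the disk so that parallel transport in $\operatorname{End}V_j$ along its radii has norm at most $e^{\varepsilon\ell_j/2}$. The flat projections $\Pi_\alpha$ which equal $\pi_\alpha$ at $x$ then satisfy $|\Pi_\alpha-\pi_\alpha|=o(1)$ on the disk. In particular they are bounded, so the limit norm is the maximum of the norms of the components. If $v$ is flat and $\Pi_\alpha v=v$, then \eqref{eq:theta} gives
\[
d\log|v|=-2\ell_j\operatorname{Re}\eta_\alpha+o(\ell_j).
\]
Hence orthonormal bases of the images of the $\Pi_\alpha$ at $x$ define an adapted basis of $V$, with functions $-2\operatorname{Re}\int_x\eta_\alpha$.
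\end{proof}

\begin{prop}\label{prop:cont}
Let $y_j,y'_j\in M$ and $\ell_j,\ell'_j\to\infty$. Suppose that
\[
\lim|f(y_j)|^{1/\ell_j}=\lim|f(y'_j)|^{1/\ell'_j}\quad\text{in }[0,\infty]
\]
for every $f\in R$. Then $\ell_j^{-1}\cdot h(y_j)$ and $(\ell'_j)^{-1}\cdot h(y'_j)$ have the same limit in $\bS$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:growth}, if one limit is $\infty$ then so is the other. Otherwise we may assume both sequences bounded, and Lemma~\ref{lem:limit} gives local systems over two fields $L$ and $L'$. The maps $R\to L$ and $R\to L'$ induce the same seminorm on $R$, so the subfields generated by their images are isometric. Embed $L$ and $L'$ over this subfield in a common non-archimedean field. Over it the two local systems have the same traces, hence the same semisimplification. Proposition~\ref{prop:unicity} applies.
\end{proof}

\subsection{Algebraic models}
For $0<|t|<1$ put $\ell(t):=-\log|t|$, and define
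\[
\fh(y,t):=\ell(t)^{-1}\cdot h(y)\in\bS,\qquad y\in Y.
\]
A \emph{model} is a projective variety $\cY$ containing $Y_\rB\times\bC^*$ as a dense open subset, on which $t$ extends to a morphism to $\bP^1$. Let $\cY_0$ be the fiber over $t=0$. For $O\subset\cY$ we write $O^*:=O\cap(Y\times\{0<|t|<1\})$.

\begin{prop}\label{prop:model}
For every $\varepsilon>0$ there is a model in which each irreducible component $D$ of $\cY_0$ has a Euclidean neighborhood $O_D$ with $\operatorname{diam}\fh(O_D^*)\le\varepsilon$.
\end{prop}

\begin{proof}
Let $f_1,f_2,\dots$ be the elements of $R$ which are nonzero on $Y$. Let $\lambda_{a,m}(y,t)$ be the point of $[-m,m]$ nearest to $\log|f_a(y)|/\ell(t)$. There is an integer $m$ with the following property: if two points have $|t|<1/m$, and their values of $\lambda_{a,m}$ differ by at most $2/m$ for all $a\le m$, then their images under $\fh$ are at distance at most $\varepsilon$. Indeed, a sequence of counterexamples would contradict Proposition~\ref{prop:cont}.

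By taking the closure of a graph, choose a model on which the functions
\[
\varphi_{a,b}:=f_a^m\,t^b,\qquad a\le m,\quad b\in\bZ,\ |b|\le m^2,
\]
are morphisms to $\bP^1$. Fix $D$ and $a$. If $\varphi_{a,b}$ is not identically $\infty$ on $D$, then $\varphi_{a,b+1}=t\varphi_{a,b}$ is identically zero on $D$. So there is $b_0$ such that $\varphi_{a,b}\equiv\infty$ on $D$ for $b<b_0$, and $\varphi_{a,b}\equiv0$ on $D$ for $b>b_0$. Near $D$ the former have modulus greater than one and the latter less than one. Thus $\lambda_{a,m}$ takes its values in an interval of length $2/m$ there.
\end{proof}

\section{Mixed Hodge structures over the Hitchin base}\label{sec:MHS}

Let $\cM$ be one of the complexes $\bQ$, $\IC$, $\cD$ on $Y$, and regard $h$ as a map to $\bS$. Fix a finite semialgebraic triangulation of $\bS$ with $\infty$ as a vertex. We require that, over each open simplex, $h$ be topologically trivial and the cohomology sheaves of each $Rh_*\cM$ be locally constant. We may also require that finitely many given subvarieties of $\bA$ be unions of open simplices.

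Write $\St\tau$ for the open star of an open simplex $\tau$. If $U'\subset U$ are open unions of simplices, put
\[
H^*(U,U';\cM):=H^*(h^{-1}U,h^{-1}U';\cM).
\]

\begin{prop}\label{prop:MHS}
The groups $H^*(U,U';\cM)$ carry rational MHS with the following properties.
\begin{enumerate}
\item Restriction maps, connecting maps, and the cup products defined by $\bQ\otimes\cM\to\cM$ and $\IC\otimes\IC\to\cD$ are morphisms of MHS.
\item The MHS on $H^*(\bS;\cM)$ is that of $H^*(Y_\rB,\cM)$.
\item For every $\tau$, the group $H^0(\St\tau;\bQ)$ is of type $(0,0)$, and $H^1(\St\tau;\bQ)$ has weights at most $2$.
\item There is an endomorphism $\Phi$ of $Rh_*\IC\otimes\bC$, in the derived category of sheaves on $\bS$, which acts on every $H^*(U,U';\IC)_\bC$ as the weight operator.
\end{enumerate}
\end{prop}

\begin{proof}
A bounded complex $K$ on $\bS$ which is constructible for the triangulation is the same as the diagram $\tau\mapsto R\Gamma(\St\tau,K)$ on the finite poset of simplices. This is an equivalence of derived categories \cite[\S8.1]{KS90}. The cohomology of a pair $(U,U')$ is computed from the diagram by a finite homotopy limit. We shall interleave the diagram of $Rh_*\cM$ with diagrams of Hodge-theoretic origin. The pullback of $\cM$ to $Y\times\bC^*$ is again denoted by $\cM$.

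\textbf{Step 1: topological diagrams.}
Let $x_v$ be the barycentric coordinate of a vertex $v$. Fix $\eta>0$ with $2\eta(\dim\bS+1)<1$, and put
\[
U_\tau^m:=\{x_v>m\eta\text{ for all vertices }v\text{ of }\tau\},\qquad m=0,1,2.
\]
Thus $U^0_\tau=\St\tau$. For a constructible complex, the sections over each $U_\tau^m$ compute the stalk at the barycenter of $\tau$. Define
\[
\cK^m(\tau):=\varinjlim_{\delta\to0}R\Gamma\big(\fh^{-1}(U^m_\tau)\cap\{|t|<\delta\},\cM\big),
\]
using one fixed flabby resolution of $\cM$. The homeomorphism $(y,t)\mapsto(\ell(t)^{-1}\cdot y,t)$ turns $\fh$ into $h$. It preserves $\cM$ and is isotopic to the identity. Hence the restriction maps $\cK^0\to\cK^1\to\cK^2$ are quasi-isomorphisms, and all three diagrams represent
\[
\cK:=Rh_*\cM\otimes R\Gamma(S^1,\bQ)\simeq Rh_*\cM\oplus Rh_*\cM[-1].
\]

\textbf{Step 2: algebraic diagrams.}
By Proposition~\ref{prop:model}, choose a model in which every $x_v\circ\fh$ oscillates by less than $\eta$ on every $O_D^*$. For $m=1,2$ let $A_v^m$ be the union of the components $D$ of $\cY_0$ such that $x_v\circ\fh>m\eta$ somewhere on $O_D^*$. Put $A_\tau^m:=\bigcap_{v}A_v^m$, the intersection being over the vertices of $\tau$. This is a projective subvariety of $\cY_0$, and it has two properties.
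\begin{enumerate}[label=(\alph*)]
\item Every sufficiently small neighborhood $O$ of $A_\tau^m$ satisfies $O^*\subset\fh^{-1}(U_\tau^{m-1})$.
\item Every neighborhood of $A^m_\tau$ contains $\fh^{-1}(U^m_\tau)\cap\{|t|<\delta\}$ for some $\delta>0$.
\end{enumerate}
Property (a) follows from the bound on the oscillation. For (b), suppose that points of $\fh^{-1}(U^m_\tau)$ converge to a point of a component $D$. They eventually lie in $O_D^*$, so $D\subset A_\tau^m$. Since $\cY$ is compact, (b) follows.

Let $j:Y_\rB\times\bC^*\to\cY$ be the inclusion, and define
\[
\cA^m(\tau):=R\Gamma(A^m_\tau,Rj_*\cM)=\varinjlim_{O\supset A_\tau^m}R\Gamma(O^*,\cM).
\]
By (a) and (b), restriction gives maps of diagrams $\cK^0\to\cA^1\to\cK^1\to\cA^2\to\cK^2$. In the derived category we write them as
\[
\cK\xrightarrow{\ a_1\ }\cA^1\xrightarrow{\ b_1\ }\cK\xrightarrow{\ a_2\ }\cA^2\xrightarrow{\ b_2\ }\cK,\qquad b_1a_1=b_2a_2=\mathrm{id}.
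\]
The composite $r:=a_2b_1$ is restriction along the algebraic inclusions $A^2_\tau\subset A^1_\tau$.

\textbf{Step 3: Hodge structures.}
On $Y_\rB\times\bC^*$ the complexes $\cM$ and their pairings lift to the derived category of mixed Hodge modules \cite{Sai90}. The six operations on that category, and its Betti realization, have $\infty$-categorical lifts \cite{Tub25}. Therefore $\cA^1$, $\cA^2$, the map $r$ and the cup products come from homotopy coherent diagrams in the derived category of MHS.

For a pair $(U,U')$, the map $b_1$ is surjective on cohomology and $a_2$ is injective. So $b_1$ has the same kernel as the morphism of MHS $r$. We give $H^*(U,U';\cK)$ the quotient MHS. The map $b_1$ commutes with restrictions, connecting maps and products, so these are morphisms of MHS.

The natural map $H^*(Y_\rB\times\bC^*,\cM)\to H^*(\bS,\cA^1)$ is a morphism of MHS, and its composite with $b_1$ is bijective. Thus $H^*(\bS,\cK)=H^*(Y_\rB\times\bC^*,\cM)$ as MHS. In particular the generator $\kappa$ of $H^1(\bC^*)$ has type $(1,1)$. The group $H^*(U,U';\cM)$ is the cokernel of multiplication by $\kappa$ on $H^*(U,U';\cK)$, and we give it the quotient MHS. This proves (i) and (ii).

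For (iii), it suffices to know that $H^p(A^1_\tau,Rj_*\bQ)$ has Hodge types in $[0,p]^2$. A proper hypercover reduces this to a smooth $\cY$ with simple normal crossing boundary. In that case $R^bj_*\bQ$ is a sum of constant sheaves $\bQ(-b)$ on closed strata. The claim follows from the Leray spectral sequence, because $H^a$ of a projective variety has types in $[0,a]^2$.

\textbf{Step 4: the endomorphism.}
The weight operator is an automorphism of the exact functor $H\mapsto H_\bC$. It therefore defines automorphisms $\Phi_m$ of $\cA^m\otimes\bC$ with $r\Phi_1=\Phi_2r$. Put $\Phi':=b_1\Phi_1a_1$. Then
\[
a_2\Phi'=r\Phi_1a_1=\Phi_2ra_1=\Phi_2a_2.
\]
On cohomology $a_2$ is an injective morphism of MHS, so $\Phi'$ acts on $H^*(U,U';\cK)_\bC$ as the weight operator. For $\cM=\IC$, let $\Phi$ be the component of $\Phi'$ from the summand $Rh_*\IC\otimes\bC$ to itself. It acts as the operator induced by $\Phi'$ on the cokernel of $\kappa$. This proves (iv).
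\end{proof}

\section{On the supports of the Hitchin map}\label{sec:support}

\subsection{The Lagrangian structure}
Call a closed subset of $M$ or $Y$ \emph{admissible} if it is $\bC^*$-invariant and algebraic for both structures. Irreducible components of admissible sets are admissible, and so are images and preimages under $\nu$.

\begin{lem}\label{lem:adm}
An irreducible admissible set $Z$ has even dimension $2m$. All nonempty fibers of $h|_Z$ have pure dimension $m$, and $\dim h(Z)=m$.
\end{lem}

\begin{proof}
As $\nu$ is finite, we may assume $Z\subset M$. We argue by induction on $\dim Z$. Let $Z^\circ$ be the smooth locus of the intersection of $Z$ with the stratum containing its general point. A complex analytic set which is a $C^1$ submanifold is a complex submanifold. Hence $Z^\circ$ is the same for both structures, and $Z\setminus Z^\circ$ is admissible. The tangent spaces of $Z^\circ$ are stable under $I$ and $J$, so $Z^\circ$ is hyperk\"ahler, of complex dimension $2m$.

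By (M3) and induction, $Z\cap h^{-1}(0)$ has dimension at most $m$. By semicontinuity and the $\bC^*$-action, so does every fiber of $h|_Z$.

Let $f$ and $f'$ be pullbacks of linear functions on $\bA$ of weights $a$ and $a'$. Then $f=\int_C\xi\,\tr\theta^a$ for a fixed smooth tensor $\xi$. So (M1) gives $|df|\le c(1+|h|)^{a-1}$ in the $L^2$-metric, and likewise for $f'$. The Poisson bracket on $Z^\circ$ therefore satisfies
\[
|\{f,f'\}|\le c\,(1+|h|)^{a+a'-2}.
\]
But it is homogeneous of weight $a+a'-1$, because $\sigma$ has weight one. Hence $\{f,f'\}=0$. The general fibers of $h|_{Z^\circ}$ are thus coisotropic, of dimension at least $m$, and the lemma follows.
\end{proof}

In particular $\dim Y=2k$ and $\dim B=k$. In the rest of this section, holomorphic and Hodge-theoretic notions refer to the Dolbeault structure unless stated otherwise.

\begin{prop}\label{prop:symp}
\begin{enumerate}
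\item The variety $Y_\Dol$ is symplectic: its smooth locus carries a symplectic form $\sigma$ of weight one which extends holomorphically to any resolution. The map $g$ is equidimensional, and its general fiber is a Lagrangian complex torus in the smooth locus.
\item For every fiber $F$ of $h$, one has $H^j(F,\IC)=0$ for $j>2k$, and $H^{2k}(F,\IC)$ is of type $(k,k)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $Z=\nu(Y)$, and let $Y^\circ$ be the open subset of $\nu^{-1}(Z^\circ)$ where $\nu$ is a local homeomorphism onto $Z^\circ$. Since $Y$ is normal, this is the \'etale locus for either structure. So $Y^\circ$ is hyperk\"ahler and its complement is admissible. By Lemma~\ref{lem:adm}, the complement has codimension at least two and does not dominate $B$. The assertions on $g$ now follow from that lemma, its proof, and the Arnold--Liouville theorem.

The function $\|\theta\|_{L^2}^2$ is locally bounded on $Y$ and $J$-plurisubharmonic on $Y^\circ$. It extends to a locally bounded plurisubharmonic function on a resolution of $Y_\rB$, whose Monge--Amp\`ere measure is locally finite. By (M2), the Riemannian volume of $Y^\circ$ is locally finite on $Y$. The volume form is a constant multiple of $\sigma^k\wedge\bar\sigma^k$, so $\sigma^k$ extends holomorphically to a resolution of $Y_\Dol$. Thus $Y_\Dol$ has trivial canonical sheaf and canonical singularities, and so has rational Gorenstein singularities. On such a variety a symplectic form extends to any resolution \cite[Theorem 6]{Nam01}.

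(ii) For $m>0$, the closure of the support of $\mathcal H^m(\IC)$ is topologically defined, hence admissible, and has dimension less than $2k-m$. By Lemma~\ref{lem:adm}, its intersection with $F$ has \emph{real} dimension less than $2k-m$. So these sheaves contribute to $H^j(F,\IC)$ only for $j<2k$. Since $\mathcal H^0(\IC)=\bQ$, the map $H^j(F,\bQ)\to H^j(F,\IC)$ is onto for $j\ge2k$. As $\dim F=k$, we are done.
\end{proof}

\subsection{The decomposition theorem}\label{subsec:DT}
Put $K:=Rh_*\IC$ on $\bA$. By \cite{BBD82,Sai88},
\begin{equation}\label{eq:DT}
K\simeq\bigoplus_{S,i}\mathcal P_{S,i}[-i-k].
\end{equation}
Here $S$ runs over finitely many irreducible closed subvarieties of $h(Y)$, the \emph{supports}. The perverse sheaf $\mathcal P_{S,i}$ is the intermediate extension of $\cL_{S,i}[\dim S]$, for a variation of Hodge structure $\cL_{S,i}$ on a dense open subset of $S$.

Fix $S$, and put $s:=\dim S$ and $c:=k-s$. For a general point $\phi\in S$ and a small ball $U$ around it, define
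\[
N^j:=\im\big(H^j_{S\cap U}(U,K)\to H^j(U,K)\big),\qquad N:=\bigoplus_jN^j.
\]
This is a module over $H^*(h^{-1}U)$. A summand of \eqref{eq:DT} whose support strictly contains $S$ does not contribute to $N$, since its stalks and costalks along $S$ lie in disjoint degrees. Hence
\begin{equation}\label{eq:N}
N^j=(\cL_{S,j-c})_\phi .
\end{equation}
Under this identification, a morphism $K\to K[m]$ acts on $N$ as it acts on the summands of the perverse cohomology with support $S$. Verdier duality along $S$ is given by the trace
\begin{equation}\label{eq:trace}
\operatorname{Tr}:H^{2k+2c}_{S\cap U}(U,Rh_*\cD)=H^{\rm BM}_{2s}\big(h^{-1}(S\cap U)\big)=H_0(h^{-1}\phi)\longrightarrow\bQ .
\end{equation}

\begin{lem}\label{lem:definite}
The module $N$ lies in degrees $2c\le j\le2k$, and $\omega^s:N^{2c}\to N^{2k}$ is bijective. If $\tilde x$ denotes a lift of $x$ to $H^{2c}_{S\cap U}(U,K)$, then
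\[
Q(x,y):=\operatorname{Tr}(\tilde x\cup y\cup\omega^s)
\]
is a definite symmetric form on $N^{2c}$.
\end{lem}

\begin{proof}
By \cite[Th\'eor\`eme 5.3.1]{Sai88}, the map $\omega^l:\cL_{S,k-l}\to\cL_{S,k+l}$ is an isomorphism. Moreover, the duality pairing combined with $\omega^l$ polarizes the primitive part of $\cL_{S,k-l}$, up to sign.

Proposition~\ref{prop:symp}(ii) and \eqref{eq:N} give $\cL_{S,i}=0$ for $i>2k-c$, hence also for $i<c$. This proves the first two assertions, and shows that $\cL_{S,c}$ is primitive. It is of type $(c,c)$ because $N^{2k}$ is of type $(k,k)$. A polarization of a Hodge structure of a single type is definite.
\end{proof}

\subsection{Torus actions near a support}

\begin{prop}\label{prop:free}
Let $Y'$ be a connected component of $h^{-1}(U)$, and let $N'$ be the corresponding summand of $N$. There are classes $e_1,\dots,e_{2s}\in H^1(Y')$ such that cup product gives an isomorphism
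\[
\textstyle\bigwedge^*(e_1,\dots,e_{2s})\otimes (N')^{2c}\xrightarrow{\ \sim\ }N'.
\]
\end{prop}

\begin{proof}
For $s=0$ this is Lemma~\ref{lem:definite}, so assume $s\ge1$. Write $Y'=g^{-1}(U')$ with $U'\subset B$ open and connected. Put $F:=Y'\cap h^{-1}(\phi)$, with its reduced structure. Then $H^*(Y')=H^*(F)$.

Since $Y$ is normal, a holomorphic function on $U'$ has a Hamiltonian vector field on all of $Y'$. This field preserves the fibers of $g$, which are compact, so it is complete. Any two such fields commute, as they do on the smooth fibers.

\textbf{Step 1: $\dim\Gr^W_1H^1(F)\ge2s$.}
By \cite[Theorem 2.3]{Kal06}, a symplectic variety is a finite union of smooth locally closed subvarieties which are symplectic leaves of its Poisson structure. Choose $s$ linear functions on $\bA$ which are local coordinates on $S$ at $\phi$. As $\phi$ is general, each point of $F$ lies on a smooth subvariety of its leaf which $h$ maps submersively to $S$. So a nonzero linear combination of our functions has nonzero differential on the leaf at that point. Their Hamiltonian flows therefore define an action of $\bC^s$ on $F$ with discrete stabilizers.

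Let $\Gamma$ be the Zariski closure of $\bC^s$ in the algebraic group $\operatorname{Aut}^0(F)$. It is connected and commutative. By Borel's theorem, its maximal connected affine subgroup fixes a point $y\in F$. The orbit $A=\Gamma y$ is then an abelian variety, of dimension at least $s$.

Pull $\omega$ back by the action map $\Gamma\times F\to F$ and take the slant product with $a\in H_1(\Gamma)$. We get a class in $H^1(F)$ whose restriction to $A$ is the contraction of $\omega|_A$ with $a$. Since $\omega|_A$ is a polarization, $H^1(F)\to H^1(A)$ is onto. This proves the inequality.

\textbf{Step 2: a pairing on $H^1(Y')$.}
For a smooth fiber $F_b\subset Y'$ of $g$, put
\[
\beta(e,e'):=\int_{F_b}e\cup e'\cup\omega^{k-1},\qquad e,e'\in H^1(Y').
\]
The map $g$ is equidimensional and $B$ is normal. So $F_b$ is homologous in $Y'$ to a combination of all the irreducible components $F_\alpha$ of $F$, with positive coefficients. Let $\widetilde F_\alpha$ be resolutions. The image of $H^1(F)$ in $\bigoplus H^1(\widetilde F_\alpha)$ is $\Gr_1^WH^1(F)$. A nonzero holomorphic $1$-form $\zeta$ on $\widetilde F_\alpha$ has $\sqrt{-1}\int\zeta\wedge\bar\zeta\wedge\omega^{k-1}>0$. Thus $\beta$ polarizes $\Gr_1^WH^1(F)$, and has rank at least $2s$. Choose integral classes $e_1,\dots,e_{2s}$ on whose span $\beta$ is nondegenerate.

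\textbf{Step 3: the torus.}
Let $\lambda$ be the contraction of $\sigma$ with the generator of the $\bC^*$-action. Then $d\lambda=\sigma$, and $\lambda$ is holomorphic on an equivariant resolution of $Y$. Let $a_i\in H_1(F_b,\bZ)$ be Poincar\'e dual to $e_i\cup\omega^{k-1}$. On the locus of smooth fibers define the holomorphic function
\[
z_i(b):=\int_{a_i}\lambda=\pm\int_{F_b}\lambda\wedge e_i\wedge\omega^{k-1}.
\]
Represent $e_i$ and $\omega$ by smooth forms on the resolution of $Y'$. The fibers $F_b$ have constant volume for a K\"ahler metric on the resolution, so $z_i$ is locally bounded on $U'$. It extends holomorphically to $U'$ by normality.

For a tangent vector $v$ at $b$, with lift $\tilde v$, we have $dz_i(v)=\int_{a_i}\iota_{\tilde v}\sigma$. The forms $\iota_{\tilde v}\sigma|_{F_b}$ span $H^0(F_b,\Omega^1)$. So on $F_b$ the Hamiltonian field of $z_i$ is, up to sign, the lattice vector $a_i\in H_1(F_b,\bZ)\subset\operatorname{Lie}F_b$. Its time-one map is the identity on the smooth fibers, hence on all of $Y'$. We obtain an action of $T=(S^1)^{2s}$ on $Y'$ which preserves the fibers of $h$. The orbits of the $i$-th circle have class $\pm a_i$.

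\textbf{Step 4: freeness.}
Pullback by the action of $T$, followed by slant product with the $i$-th circle, defines operators $\iota_i$ of degree $-1$. They act compatibly on $H^*(Y')$, on $\IH^*(Y')$, and on intersection cohomology with supports in $h^{-1}(S)$. So they act on $N'$. They anticommute, satisfy the Leibniz rule, and $\iota_i(e_j)=\pm\beta(e_i,e_j)$. After a linear change of the $\iota_i$ we have
\[
\iota_ie_j+e_j\iota_i=\delta_{ij}\quad\text{on }N'.
\]
Thus $N'$ is a module over the Clifford algebra $\operatorname{End}\bigwedge^*(e_1,\dots,e_{2s})$. It follows that $N'=\bigwedge^*(e_1,\dots,e_{2s})\otimes N_0$, where $N_0=\bigcap\ker\iota_i$. By Lemma~\ref{lem:definite}, $N'$ lies in degrees between $2c$ and $2k=2c+2s$. This forces $N_0=(N')^{2c}$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Choose the triangulation of \S\ref{sec:MHS} so that $h(Y)$, the supports, and the image of the singular points of $Y$ and of $g$ are unions of open simplices. In this section weights refer to the Betti MHS of Proposition~\ref{prop:MHS}. For an open simplex $\tau$, write $H^*_\tau(\cM):=H^*(\St\tau,\St\tau\setminus\tau;\cM)$.

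\begin{lem}\label{lem:trace}
If $\tau\subset h(Y)$ is an open simplex of dimension $m$, then $E_\tau:=H_\tau^{4k-m}(\cD)$ is pure of weight $4k$.
\end{lem}

\begin{proof}
We have $E_\tau=H_m^{\rm BM}(h^{-1}\tau)$. Suppose first that $m=2k$. Then $h^{-1}(\St\tau)=h^{-1}(\tau)$ is a union of smooth fibers, and $E_\tau=H^{2k}(\St\tau;\cD)$. This group is the product of $H^0(\St\tau;\bQ)$ with $\omega^k$ and with the fundamental class in $H^0(Y_\rB,\cD)$. By Lemma~\ref{lem:omega} and Proposition~\ref{prop:MHS}, it has weight $4k$.

In general, the simplices of $h(Y)$ lift along the finite map $B\to\bA$ to a cell decomposition of $B$. Since $g$ has connected fibers, $E_\tau$ has a basis indexed by the cells over $\tau$. If $\tau$ is a facet of $\tau'$, the connecting map $E_{\tau'}\to E_\tau$ sends each cell, up to sign, to its face over $\tau$. The space $B$ has pure real dimension $2k$. So for $m<2k$ the map $\bigoplus_{\tau'}E_{\tau'}\to E_\tau$ is onto, and we conclude by descending induction on $m$.
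\end{proof}

Let $S$ be a support and $\tau\subset S$ an open simplex of dimension $2s$. Then $\St\tau\cap S=\tau$. Take the general point $\phi$ of \S\ref{subsec:DT} in $\tau$. By constructibility,
\[
N^j=\im\big(H^j_\tau(\IC)\to H^j(\St\tau;\IC)\big),
\]
so $N^j$ is a rational MHS.

\begin{prop}\label{prop:pure}
The MHS $N^j$ is pure of weight $2(j-c)$.
\end{prop}

\begin{proof}
We begin with $j=2c$. The source of the trace \eqref{eq:trace} is $E_\tau$. By Lemma~\ref{lem:trace} and its proof, $E_\tau$ is a sum of copies of $\bQ(-2k)$. As $\omega$ has type $(2,2)$, the form of Lemma~\ref{lem:definite} is a morphism of MHS
\[
Q:N^{2c}\otimes N^{2c}\longrightarrow\bQ(-2k+2s)=\bQ(-2c).
\]
Hence the rational subspace $W_{2c-1}N^{2c}$ is isotropic. Since $Q$ is definite, this subspace is zero. Since $Q$ is nondegenerate, the weights of $N^{2c}$ are symmetric about $2c$. So $N^{2c}$ is pure of weight $2c$, and $N^{2k}=\omega^sN^{2c}$ is pure of weight $2c+4s=4k-2c$.

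Now let $2c\le j\le2k$, and put $H:=H^1(\St\tau;\bQ)$. Its weights are at most $2$ by Proposition~\ref{prop:MHS}(iii). By Proposition~\ref{prop:free}, cup product gives a surjection and an injection of MHS
\[
H^{\otimes(j-2c)}\otimes N^{2c}\twoheadrightarrow N^j\hookrightarrow\operatorname{Hom}\big(H^{\otimes(2k-j)},N^{2k}\big).
\]
The weights on the left are at most $2(j-2c)+2c=2(j-c)$. The weights on the right are at least $4k-2c-2(2k-j)=2(j-c)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main:PW} and~\ref{main:local}]
Restrict the endomorphism $\Phi$ of Proposition~\ref{prop:MHS}(iv) to $\bA$. It acts on the perverse truncations of $K_\bC$, and on
\[
{}^p\mathcal H^{i+k}(K_\bC)=\bigoplus_S\mathcal P_{S,i}\otimes\bC .
\]
It preserves each summand, and its action there is determined by its action on a general stalk of $\cL_{S,i}$. By \eqref{eq:N} this stalk is $N^{i+c}$, which has weight $2i$ by Proposition~\ref{prop:pure}. Hence
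\begin{equation}\label{eq:eigen}
\Phi=2^{2i}\cdot\mathrm{id}\quad\text{on }{}^p\mathcal H^{i+k}(K_\bC).
\end{equation}

Let $H$ be either $\IH^j(Y)$ or a stalk $\mathcal H^j(K)_\phi=H^j(\St\tau;\IC)$, where $\phi\in\tau$ is any point of $\bA$. Then $\Phi$ preserves the perverse filtration of $H_\bC$, and by \eqref{eq:eigen} it acts on $\Gr_i^P$ as $2^{2i}$. It also acts on $H_\bC$ as the weight operator. So only even weights occur, and $P_iH_\bC$ is the sum of the eigenspaces with eigenvalue at most $2^{2i}$. In other words,
\[
P_iH=W_{2i}H=W_{2i+1}H.
\]

For $H=\IH^j(Y)$ the MHS is that of $Y_\rB$, by Proposition~\ref{prop:MHS}(ii). This proves Theorem~\ref{main:PW}.

A stalk is the direct sum of the groups $H^j(F,\IC)$ over the connected components $F$ of the fiber. The summands are cut out by idempotents of $H^0(\St\tau;\bQ)$, which have type $(0,0)$, so they are sub-MHS. The decomposition also respects $P$, because it is induced by the finite map $B\to\bA$. With Proposition~\ref{prop:MHS}(i), this proves Theorem~\ref{main:local}.
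\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:cor}]
The variety $Y_\rB$ and its weight filtration depend on $X$ only through $\pi_1(X)$, which gives (i). Relative hard Lefschetz for the class $\omega$ of Lemma~\ref{lem:omega} gives isomorphisms
\[
\omega^l:\Gr^P_{k-l}\IH^j(Y)\to\Gr^P_{k+l}\IH^{j+2l}(Y),
\]
and Theorem~\ref{main:PW} turns them into (ii). If $Y$ is a rational homology manifold then $\IH^*(Y)=H^*(Y)$, and (iii) follows from the multiplicativity of the weight filtration.
\end{proof}

\end{document}
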